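\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\epsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\dimp}{\dim_{\mathrm P}}
\newcommand{\ubox}{\overline{\dim}_{\mathrm B}}
\newcommand{\lbox}{\underline{\dim}_{\mathrm B}}
\newcommand{\dg}[1]{\langle #1\rangle}
\newcommand{\err}{\operatorname{err}}
\newcommand{\step}[2]{\par\medskip\noindent Step #1: #2.\par\nopagebreak}

\begin{document}
\title[Sum-product estimates for fractal sets]{Asymptotically sharp sum-product estimates for arbitrary fractal sets}
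\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $A\subset\R$ is any Borel set of Hausdorff dimension $s$, then the packing dimensions of $A+A$ and $AA$ add up to at least $(3-o(1))s$ as $s\to0$. For $k$-fold sums and products the bound is $(k+1-o(1))s$. The constants $3$ and $k+1$ are optimal, and no regularity of $A$ is assumed.
\end{abstract}
\maketitle

\section{Introduction}
This paper contains two results. The first determines the best constant in a fractal sum-product inequality, in the limit of small dimension. The second concerns sums with subsets of a curve. Throughout,
$$\omega(s):=(\log(1/s))^{-1/26}.$$

\subsection{Sum-product results}
Write $kA=A+\dots+A$ and $A^{(k)}=A\cdots A$, with $k$ terms in each. Katz and Tao \cite{KT} asked for quantitative growth of $A+A$ or $AA$ when $A$ is a fractal set, and Bourgain \cite{B} proved that some growth occurs. The argument of Elekes \cite{El}, together with the Furstenberg estimate of Ren and Wang \cite{RW}, gives
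\begin{equation}\label{eq.rw}
\lbox(A+A)+\ubox(AA)\ge 5s/2,\qquad s=\dimh A\le 2/3.
\end{equation}
For the larger of the two terms, and $s\le1/2$, Cushman and O'Regan \cite{CO} improved the resulting bound $5s/4$ to $29s/23$; see also \cite{DO1}. They ask what the correct lower bounds are, and point out that the answer is unclear even when $s$ is small. Our first theorem answers this for the left side of \eqref{eq.rw}, to leading order as $s\to0$.

\begin{theorem}\label{thm.main}
For each $k\ge2$ there is $C_k$ such that the following holds. Let $A\subset\R$ be a bounded Borel set with $\dimh A=s\in(0,1/2]$. Then each of
$$\dimp(kA)+\dimp(A^{(k)}),\quad \lbox(kA)+\dimp(A^{(k)}),\quad \dimp(kA)+\lbox(A^{(k)})$$
is at least $(k+1-C_k\omega(s))s$.
\end{theorem}

For every $s$ there is a set for which all three quantities are at most $(k+1)s$, see Remark \ref{rem.sharp}. One cannot use the lower box dimension in both terms, by an example in \cite{MO}. Since $\dimp\le\ubox$, the case $k=2$ gives
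$$\max\{\lbox(A+A),\ubox(AA)\}\ge(3/2-o(1))s\qquad\text{as }s\to0.$$
It also gives `few products, many sums': if $\dimp(AA)=s$, then $\lbox(A+A)\ge(2-o(1))s$.

Bounds of this strength were known only under structural hypotheses. For Ahlfors regular sets of dimension $s\le1/2$, O'Regan \cite{OR} obtained the exponent $4/3$, and Orponen and Shmerkin \cite{OS} replaced $5s/2$ in \eqref{eq.rw} by $3s$. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} removed regularity from the underlying Furstenberg estimate, but retain a `spread-out' hypothesis, which is a weak form of uniform perfectness. An arbitrary set of positive dimension need not carry a spread-out measure.

For large $k$, Theorem \ref{thm.main} is a fractal counterpart of the theorem of Bourgain and Chang \cite{BC} for integers, with growth linear in $k$. Linear growth fails for finite sets of real numbers \cite{BSSZ}. We are not aware of an earlier bound for arbitrary fractal sets in which the coefficient of $s$ tends to infinity with $k$.

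The theorem is asymptotic. The constants are poor, and it improves on earlier bounds only when $s$ is very small. We do not know whether the term $\omega(s)$ can be removed, and we do not claim that $3/2$ is the best constant for the maximum of the two dimensions.

\subsection{Sums with a curved set}
Fix $f\in C^2([1,2])$ with $f''$ nowhere zero, and let $\gamma(x)=(x,f(x))$.

\begin{theorem}\label{thm.curve}
Let $k\ge2$, and let $\Gamma\subset\gamma([1,2])$ be a Borel set with $\dimh\Gamma=s\in(0,1/2]$. If $P\subset\R^2$ is a Borel set with $\dimh P\le ks$, then
$$\dimp(\Gamma+P)\ge s+\dimh P-C_k\omega(s)s.$$
Moreover, $\dimp(k\Gamma)\ge(k-C_k\omega(s))s$.
\end{theorem}

This is false for Hausdorff dimension: on the parabola one can have $\dimh(k\Gamma)\le3s$ for every $k$, see \cite{O1}.

\subsection{The method}
One step of our argument resembles an idea from the incidence theorem of Demeter and O'Regan \cite{DO2}. They make two simultaneous two-ends reductions. One finds the length $L$ over which the points on a tube spread out. The other finds the angle $L'$ over which the tubes through a point spread out. Incidences are then counted inside $LL'\times L$ rectangles.

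We use similar rectangles for many pairs $(L,L')$ at once. Suppose that the fibres of a projection split at scale $L$, and the set of directions splits at scale $L'$. Lemma \ref{lem.rect} shows that the projected measure then typically looks like Lebesgue measure near the scale $LL'$. On a logarithmic axis, the set of scales at which the projection is full thus contains a sumset.

If the projection has small dimension, this sumset is small, and the scales involved must be nearly periodic. This happens in the examples of \cite{OrRen}. However, a direction set whose box dimension is comparable to its Hausdorff dimension splits on every interval $[W,CW]$ of the logarithmic axis. Taking $W$ somewhat smaller than the period gives a contradiction. We apply this with directions coming from $A$ itself; if $A$ has large packing dimension, Theorem \ref{thm.main} is trivial.

Comparing projections in two nearby directions is an idea used by Orponen \cite{O2} and Wu \cite{Wu}. Lemma \ref{lem.rect} is an elementary substitute for the inverse theorem of Hochman \cite{H} used in \cite{Wu}. The periodicity comes from an argument of Green and Ruzsa \cite{GR}. Section \ref{sec.proofs} combines the configuration of \cite{El} with local entropy averages, as in \cite{HS}.

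\subsection{Definitions and notation}
We write $\dimh$, $\dimp$, $\lbox$, $\ubox$ for Hausdorff, packing, lower box and upper box dimension. The $r$-covering number of $A$ is $N_r(A)$, the size of a finite set $E$ is $\#E$, and $\|x\|$ is the distance from $x$ to $\Z$. Logarithms are to base $2$. The letter $C$ denotes a large absolute constant, which may change from line to line.

For $x\in\R$ let $[x]_j=\lfloor2^jx\rfloor$; for vectors this is applied to each coordinate. Shannon entropy and mutual information are denoted by $H$ and $I$. We use without comment the chain rule, the fact that conditioning reduces entropy, and the bound $H(Z|Z')\le\log m$ when $Z'$ determines $Z$ up to $m$ possibilities. For discrete $Z$, we write $p(Z|Z')$ for the conditional probability, given $Z'$, of the value that $Z$ actually takes. Thus $H(Z|Z')=-\E\log p(Z|Z')$.

For a bounded random vector $Z$ put
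$$h(Z)=\liminf_{N\to\infty}H([Z]_N)/N.$$
We call $Z$ \emph{$s$-Frostman} if $\PP(Z\in B(x,r))\le C_0r^s$ for some $C_0$ and all $x,r$. In that case $H([Z]_N)\ge sN-O(1)$.

\section{Auxiliary results}
The first lemma is standard.

\begin{lemma}\label{lem.dim}
Let $A\subset\R^d$ be a Borel set.
\begin{enumerate}
\item If $0<s'<\dimh A$ and $\dimp A<u$, then there is an $s'$-Frostman random variable whose support is a compact subset of $A$ with upper box dimension less than $u$.
\item If a bounded random variable $Z$ takes values in $A$, then
$$\limsup_{N\to\infty}H([Z]_N)/N\le\dimp A,\qquad h(Z)\le\lbox A.$$
\end{enumerate}
\end{lemma}
\begin{proof}
If $u>\dimp A$, then $A$ is covered by countably many compact sets $A_i$ with $\ubox A_i<u$. For (1), apply Frostman's lemma to a set $A\cap A_i$ of Hausdorff dimension greater than $s'$. For (2), finitely many $A_i$ contain $Z$ with probability at least $1-\e$, so $H([Z]_N)\le(u+d\e)N+O(1)$. The last inequality is immediate.
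\end{proof}

We need two facts from \cite[Chapters 2 and 6]{TV}, for finite nonempty $F,Y\subset\Z$. The Pl\"unnecke--Ruzsa inequality says that $\#(F-F)\le D\#F$ implies $\#(3F-2F)\le D^5\#F$. Ruzsa's covering lemma says that $\#(F+Y)\le D'\#F$ implies $Y\subset X+F-F$ for some $X$ with $\#X\le D'$.

The next lemma is essentially due to Green and Ruzsa \cite{GR}. We include the proof of the version that we use.

\begin{lemma}\label{lem.arc}
Let $D\ge2$, $0<\tau<1/4$ and $M\ge1$. Suppose that a finite nonempty $F\subset\Z$ satisfies
$$\#(F-F)\le D\#F,\qquad \#(F-F)\le(\tau/D)^{CD^5}M.$$
Then there is $\alpha\in[1/M,1/2]$ such that $\|\alpha x\|\le\tau$ for all $x\in F-F$.
\end{lemma}
\begin{proof}
Let $B=F-F$ and $d=D^5$. By the two facts above, $B+B\subset B+X$ with $\#X\le d$. Hence $mB\subset B+(m-1)X$, and $\#(mB)\le m^d\#B$ for all $m\ge2$. Take $m=\lceil(CD^6/\tau^2)^2\rceil$. By hypothesis we may assume that $4m^d\#B\le M$.

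Let $e(x)=e^{2\pi ix}$ and $\phi(\alpha)=(\#B)^{-1}\sum_{y\in B}e(\alpha y)$. Parseval and Cauchy--Schwarz give
$$\int_0^1|\phi|^2=\frac1{\#B},\qquad\int_0^1|\phi|^{2m}\ge\frac1{\#(mB)}\ge\frac1{m^d\#B}.$$
The arc $\|\alpha\|<1/M$ contributes at most $2/M$ to the second integral, which is at most half of the lower bound. So there is $\alpha\in[1/M,1/2]$ with $|\phi(\alpha)|^{2m-2}\ge m^{-d}/2$. It follows that $1-|\phi(\alpha)|\le Cdm^{-1/2}$.

Write $z=\phi(\alpha)/|\phi(\alpha)|$, so that
$$\sum_{y\in B}|e(\alpha y)-z|^2=2\#B\,(1-|\phi(\alpha)|).$$
Let $x=a-a'$ with $a,a'\in F$. For each $c\in F$, the elements $a-c$ and $a'-c$ of $B$ differ by $x$. Using the triangle inequality and summing over $c$, we get
$$16\|\alpha x\|^2\#F\le|e(\alpha x)-1|^2\#F\le8\#B\,(1-|\phi(\alpha)|).$$
Therefore $\|\alpha x\|^2\le CD^6m^{-1/2}\le\tau^2$, for a suitable constant in the choice of $m$.
\end{proof}

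\section{A projection estimate}
Both theorems will follow from the proposition below. It says that, apart from a small amount of entropy, a typical projection at scale $\delta=2^{-N}$ locates a point to within $\delta^{1-\lambda}$.

\begin{proposition}\label{prop.proj}
Let $K\ge2$ be an integer, let $0<\lambda\le1/2$, and let
\begin{equation}\label{eq.small}
0<s\le2^{-C(K/\lambda)^{13}}.
\end{equation}
Let $\nu$ be a probability measure on $[-C_0,C_0]$ such that
\begin{equation}\label{eq.nu}
\nu(B(x,r))\le C_0r^s,\qquad N_r(\operatorname{spt}\nu)\le C_0r^{-Ks}\qquad(x\in\R,\ 0<r\le1).
\end{equation}
Then the following holds for all $N\ge N_0(K,\lambda,s,C_0)$. If $(T,U)$ is a random point of $[0,1)^2$ and $[(T,U)]_N$ takes at most $2^{KsN}$ values, then
$$\int H\big([T]_{\lfloor(1-\lambda)N\rfloor}\,\big|\,[U-\theta T]_N\big)\,d\nu(\theta)\le\lambda sN.$$
\end{proposition}

\subsection{Two sets of scales}
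Fix a random point $(T,U)$ of $[0,1)^2$, a number $0<\e<1/2$, and integers $n,M\ge1$. We work in base $b=2^n$ and write $\dg{x}_j=\lfloor b^jx\rfloor$. Let $\xi$ be uniform on $[0,1)$ and independent of $(T,U)$. For $\theta\in\R$ put
$$G=G_\theta=U-\theta T+\xi.$$
Define two random subsets of $\{0,\dots,M-1\}$ by
\begin{align*}
E_\theta&=\{j:\ p(\dg T_{j+1}\,|\,\xi,\dg T_j,\dg G_M)\le\e\},\\
S_\theta&=\{y:\ p(\dg G_{y+1}\,|\,\xi,\dg G_y)\le(\e b)^{-1}\}.
\end{align*}
The first records the scales at which the fibre through $(T,U)$ splits. The second records the scales at which the projection is nearly full.

For $\ell\ge1$, let $\Lambda_\ell(\theta)$ be the set of integers $w\ge0$ such that
\begin{equation}\label{eq.good}
\E\,\#\{j\in E_\theta:\ j+w\le M,\ j+w-i\notin S_\theta\}\le20\e M\quad\text{for each }1\le i\le\ell.
\end{equation}
We say that $\theta$ and $\theta'$ \emph{split at $w$} if $b^{-w-1}<|\theta-\theta'|\le b^{-w}$.

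\begin{lemma}\label{lem.rect}
There are $K_1=K_1(\e,n,\ell)$ and sets $B_\theta\subset\Z$ with $\#B_\theta\le K_1$, such that the following holds. If $\theta,\theta'$ split at $w\ge0$ and $w\notin B_\theta\cup B_{\theta'}$, then $w\in\Lambda_\ell(\theta)$.
\end{lemma}
\begin{proof}
Let $\eta=\e/(4b^{\ell+2})$. Choose an integer $q$ with $\rho:=b^{-q}\le\e\eta^2/8$. In particular, $q>\ell$.

\step{1}{The sets $B_\theta$}
For $w\ge q$ define
$$m_\theta(w)=\frac1M\sum_{j=0}^{M-1}I\big(\dg T_{j+q};\dg G_{j+w+q}\,\big|\,\xi,\dg T_j,\dg G_{j+w-q}\big).$$
For fixed $j$, the quantity $I_y=I(\dg T_{j+q};\dg G_y\,|\,\xi,\dg T_j)$ is nondecreasing in $y$ and lies in $[0,qn]$. The $j$th summand equals $I_{j+w+q}-I_{j+w-q}$. Thus $\sum_wm_\theta(w)\le2q^2n$, and the size of
$$B_\theta:=\{0,\dots,q-1\}\cup\{w\ge q:\ m_\theta(w)>\e\eta^2\}$$
is bounded in terms of $\e,n,\ell$.

\step{2}{Rescaling a rectangle}
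Let $\theta,\theta',w$ be as in the statement. Fix $1\le i\le\ell$ and, for now, $0\le j<M$. Put
$$t=b^jT-\dg T_j\in[0,1),\qquad x=b^{j+w}G_\theta,\qquad x'=b^{j+w}G_{\theta'}.$$
Then
\begin{equation}\label{eq.shear}
x'=x+\Delta t+c,\qquad \Delta=b^w(\theta-\theta'),\quad b^{-1}<|\Delta|\le1,
\end{equation}
where $c=\Delta\dg T_j$. We condition on
$$Q=(\xi,\dg T_j,\dg x_{-q},\dg{x'}_{-q}).$$
This confines $(T,U)$ to a rectangle with dimensions about $b^{q-j-w}\times b^{-j}$.

Given $(\xi,\dg T_j,\dg x_q)$, the number $x'$ lies in an interval of length $2$. So $Q$ is determined unless this interval meets $b^q\Z$, and in that case $Q$ has at most two possible values. Since $\xi$ is uniform and $j+w\ge q$, the probability that $x'$ is within $2$ of $b^q\Z$ is $4\rho$. Hence $H(Q\,|\,\xi,\dg T_j,\dg x_q)\le4\rho$, and
$$I(\dg t_q;\dg x_q\,|\,Q)\le I(\dg t_q;\dg x_q\,|\,\xi,\dg T_j,\dg x_{-q})+4\rho.$$
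The first term on the right is the $j$th summand of $m_\theta(w)$. The same estimate holds with $x'$ and $\theta'$ in place of $x$ and $\theta$.

Let $\hat t=\rho\dg t_q$. Call a value $t_1$ of $\hat t$ \emph{typical} for $Q$ if further conditioning on $\hat t=t_1$ changes the conditional law of each of $\dg x_q$ and $\dg{x'}_q$ by at most $\eta$ in total variation. By the inequalities of Pinsker and Markov, the average over $j$ of the probability that $\hat t$ is not typical is at most
\begin{equation}\label{eq.atyp}
\eta^{-2}(m_\theta(w)+m_{\theta'}(w)+8\rho)\le3\e.
\end{equation}
Call $Q$ \emph{broad} if it has two typical values more than $1/b$ apart, and \emph{narrow} otherwise. From now on assume that $j+w\le M$.

\step{3}{Narrow rectangles}
If $Q$ is narrow and $\hat t$ is typical, then $\dg T_{j+1}$ lies in a set of at most two values determined by $Q$. By \eqref{eq.shear}, the triple $(\xi,\dg T_j,\dg G_M)$ determines $Q$ up to two possibilities. So, given this triple, $\dg T_{j+1}$ lies in a set of at most four values. Each value for which $j\in E_\theta$ has conditional probability at most $\e$. Therefore
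\begin{equation}\label{eq.narrow}
\PP(j\in E_\theta,\ Q\text{ is narrow},\ \hat t\text{ is typical})\le4\e.
\end{equation}

\step{4}{Broad rectangles}
Fix a broad $Q$, with typical values $t_1,t_2$ such that $|t_1-t_2|>1/b$. Let $d=\Delta(t_1-t_2)$, so that $b^{-2}<|d|\le1$. Write $Z^r$ for the closed $r$-neighbourhood of a Borel set $Z\subset\R$. Using typicality and \eqref{eq.shear} in turn, we find
\begin{align*}
\PP(x\in Z\,|\,Q)&\le\PP(x\in Z^\rho\,|\,Q,\hat t=t_1)+\eta\\
&\le\PP(x'\in Z^{2\rho}+\Delta t_1+c\,|\,Q,\hat t=t_1)+\eta\\
&\le\PP(x'\in Z^{3\rho}+\Delta t_1+c\,|\,Q,\hat t=t_2)+3\eta\\
&\le\PP(x\in Z^{4\rho}+d\,|\,Q,\hat t=t_2)+3\eta\\
&\le\PP(x\in Z^{5\rho}+d\,|\,Q)+4\eta.
\end{align*}
Let $L=\lceil b^i/|d|\rceil\le b^{\ell+2}$. Then $5L\rho\le1$ and $4L\eta\le\e$. Iterating the last estimate and averaging gives
\begin{equation}\label{eq.inv}
\PP(x\in Z\,|\,Q)\le\e+\sup_{z\in\R}\frac1L\#\{0\le a<L:\ z-ad\in Z^1\}.
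\end{equation}

Given $\xi$, the event $j+w-i\notin S_\theta$ has the form $x\in\cH$. Here $\cH$ is a union of $b$-adic intervals of length $b^{i-1}$, with at most $\e b$ of them in each $b$-adic interval of length $b^i$. The progression in \eqref{eq.inv} has diameter less than $b^i$. So it comes within distance $1$ of at most $3\e b$ intervals of $\cH$. The $1$-neighbourhood of each contains at most $4b^{i-1}/|d|$ terms of the progression. Thus
\begin{equation}\label{eq.broad}
\PP(j+w-i\notin S_\theta\,|\,Q)\le13\e.
\end{equation}
Adding \eqref{eq.atyp}, \eqref{eq.narrow} and \eqref{eq.broad} proves \eqref{eq.good}.
\end{proof}

Next we show that $\Lambda_\ell(\theta)$ has no long multiplicative gaps. This is the only place where \eqref{eq.nu} is used.

\begin{lemma}\label{lem.many}
Suppose that \eqref{eq.nu} holds and $b^s\ge16$. Then for every integer $W\ge1$,
$$\nu\{\theta:\ \#(\Lambda_\ell(\theta)\cap[W,4KW))<KsW\}\le CC_0^2b^{K_1}b^{-KsW}.$$
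\end{lemma}
\begin{proof}
If every pair of distinct points of a set $\Theta\subset\R$ splits at an element of a finite set $Z$, then $\#\Theta\le b^{\#Z}$. Indeed, if $w=\min Z$, then $\Theta$ is covered by $b$ intervals of length $b^{-w-1}$. No pair within one of these splits at $w$, so the claim follows by induction.

Cover $\operatorname{spt}\nu$ by at most $CC_0b^{KsW}$ intervals of length $b^{-W}$. Divide the directions in the statement which lie in one such interval into classes, according to the set
$$Z=(B_\theta\cup\Lambda_\ell(\theta))\cap[W,4KW).$$
There are at most $2^{4KW}\le b^{KsW}$ classes, and $\#Z\le K_1+KsW$ for each of them.

Let $\theta,\theta'$ be in the same class, with $|\theta-\theta'|>b^{-4KW}$. They split at some $w\in[W,4KW)$, and Lemma \ref{lem.rect} shows that $w\in Z$. Hence the class is covered by $b^{K_1+KsW}$ balls of radius $b^{-4KW}$. Each ball has measure at most $C_0b^{-4KsW}$. Multiplying these four bounds gives the result.
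\end{proof}

\subsection{Proof of Proposition \ref{prop.proj}}
\begin{proof}
\step{1}{Parameters and directions}
Set
$$R=K/\lambda,\quad J=\lceil700R^2\rceil,\quad\tau=\lambda(8K)^{-J-2},\quad\e=\Big(\frac{\lambda s}{1000J}\Big)^2.$$
Choose $n\ge8(\log(1/\e)+1)/(\lambda s)$. Then $b=2^n$ satisfies $b\ge\e^{-4}$ and $b^s\ge16$. Let $M=\lfloor N/n\rfloor$. Below, $o(1)$ refers to $N\to\infty$ with all other parameters fixed.

Sum Lemma \ref{lem.many}, with $\ell=1$, over $W\ge w_0$. If $w_0=w_0(K,\lambda,s,C_0)$ is large, then outside a set of $\theta$ of measure $\lambda s/16$ we have
\begin{equation}\label{eq.near}
\Lambda_1(\theta)\cap[W,4KW)\ne\emptyset\quad\text{for every integer }W\ge w_0.
\end{equation}
Now let $\ell=2w_0$, and apply Lemma \ref{lem.many} again, with $W=\lfloor\lambda M/(4K)\rfloor$. Outside a set of $\theta$ of measure $o(1)$, the set $\Lambda_\ell(\theta)\cap[W,4KW)$ has at least $KsW$ elements. Take a maximal $\ell$-separated subset of it, and let $F$ be the union of the corresponding blocks $\{w-\ell,\dots,w-1\}$. These blocks are disjoint, and for large $N$
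\begin{equation}\label{eq.F}
\#F\ge KsW/2\ge\lambda sM/10.
\end{equation}

Fix $\theta$ outside both exceptional sets. Write $S=S_\theta$ and
$$E=E_\theta\cap[0,(1-\lambda)M),\qquad\err(a)=\#\{j\in E:\ j+a\notin S\}.$$
By \eqref{eq.good},
\begin{equation}\label{eq.err}
\E\err(a)\le20\e M
\end{equation}
whenever $a\in F$, and whenever $a=w-1$ with $w\in\Lambda_1(\theta)$ and $w\le\lambda M$. Call an outcome $(T,U,\xi)$ \emph{bad} if $\#E\ge\lambda sM/4$. In Steps 2 to 4 we prove that
\begin{equation}\label{eq.goal}
\PP(\text{bad})\le\lambda s/4.
\end{equation}

\step{2}{Regular outcomes}
Each $y\in S$ has $-\log p(\dg G_{y+1}|\xi,\dg G_y)\ge\log(\e b)\ge3n/4$. Summing over $y$ gives
$$\tfrac34n\,\#S\le-\log p(\dg G_M\,|\,\xi).$$
Given $\xi$, the variable $\dg G_M$ takes $O_{n,C_0}(b^{KsM})$ values. So the right side is at most $(K+\frac12)snM$ with probability $1-o(1)$.

Call an outcome \emph{regular} if
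$$\#S\le2KsM\qquad\text{and}\qquad\sum_{a\in F}\err(a)\le\sqrt\e\,M\#F.$$
By the preceding bound, \eqref{eq.err} and Markov's inequality, an outcome fails to be regular with probability at most $20\sqrt\e+o(1)$. If no outcome is both bad and regular, then \eqref{eq.goal} follows. So we assume that such an outcome exists.

\step{3}{Finding a period}
Fix one bad regular outcome, for this step only, and let
$$F'=\{a\in F:\ \err(a)\le\#E/4\}.$$
Regularity and the choice of $\e$ give $\#F'\ge\frac9{10}\#F$. If $a,a'\in F'$, then for at least $\#E/2$ values of $j$ both $j+a$ and $j+a'$ lie in $S$. Thus $a-a'$ has at least $\#E/2$ representations as a difference of elements of $S$. Hence, using \eqref{eq.F},
$$\#(F'-F')\le\frac{2(\#S)^2}{\#E}\le\frac{32K^2sM}{\lambda}\le400R^2\,\#F'.$$
We apply Lemma \ref{lem.arc} with $D=400R^2$. Its second hypothesis follows from \eqref{eq.small}, since $D^5\log(D/\tau)\le CR^{13}$. We obtain $\alpha\in[1/M,1/2]$ with
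\begin{equation}\label{eq.alpha}
\|\alpha x\|\le\tau\quad\text{for all }x\in F'-F'.
\end{equation}
The set $F'$ contains nine tenths of some block of $2w_0$ consecutive integers. Therefore $1,\dots,w_0\in F'-F'$. Applying \eqref{eq.alpha} to these in turn gives $\alpha w_0\le\tau$.

Let $W_i=(8K)^i\lceil\tau/\alpha\rceil$ for $1\le i\le J$. Since $W_i\ge w_0$, by \eqref{eq.near} we may pick $w_i\in\Lambda_1(\theta)\cap[W_i,4KW_i)$. Then
$$w_{i+1}-w_i\ge4KW_i\ge\frac{32\tau}\alpha,\qquad w_J\le\frac{(8K)^{J+1}\tau}\alpha=\frac{\lambda}{8K\alpha}.$$
In particular, every $w_i$ is at most $\lambda M$, and
\begin{equation}\label{eq.sep}
\|\alpha(w_i-w_{i'})\|\ge32\tau\quad\text{for }i\ne i'.
\end{equation}
From now on $F'$, $\alpha$ and the $w_i$ are fixed, and do not depend on the outcome.

\step{4}{Disjoint translates}
By \eqref{eq.err}, outside an event of probability $20J\sqrt\e$ we have
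\begin{equation}\label{eq.errnear}
\sum_{i=1}^J\err(w_i-1)\le\sqrt\e\,M.
\end{equation}
We claim that no bad regular outcome satisfies \eqref{eq.errnear}. This proves \eqref{eq.goal}, because $20(J+1)\sqrt\e\le\lambda s/25$.

Suppose that one does. Let $E'$ consist of those $j\in E$ for which $j+a\in S$ for at least nine tenths of the $a\in F$. By regularity,
$$\#E'\ge\#E-10\sqrt\e\,M\ge\lambda sM/8.$$
For $j\in E'$ we have $\#((j+F')\cap S)\ge\frac8{10}\#F$. By \eqref{eq.alpha}, the sets $j+F'$ and $j'+F'$ are disjoint whenever $\|\alpha(j-j')\|>\tau$. So a subset of $E'$ whose elements are pairwise separated in this sense has size at most
$$\frac{\#S}{\frac8{10}\#F}\le25R.$$
Taking a maximal such subset and pigeonholing, we find $E''\subset E'$ with
$$\#E''\ge\frac{\lambda sM}{200R},\qquad\|\alpha(j-j')\|\le2\tau\quad\text{for }j,j'\in E''.$$
By \eqref{eq.sep}, the $J$ translates $E''+w_i-1$ are pairwise disjoint. By \eqref{eq.errnear}, all but $\sqrt\e\,M$ of their elements lie in $S$. Hence
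$$J\,\frac{\lambda sM}{200R}\le2KsM+\sqrt\e\,M\le3KsM.$$
This gives $J\le600R^2$, a contradiction.

\step{5}{Completing the proof}
By \eqref{eq.goal}, $\E\#E\le\lambda sM/2$. Given $(\xi,\dg T_j,\dg G_M)$, the digit $\dg T_{j+1}$ takes at most $b$ values, and at most $1/\e$ values on the event $j\notin E_\theta$. Therefore
$$H(\dg T_{j+1}\,|\,\xi,\dg T_j,\dg G_M)\le n\,\PP(j\in E_\theta)+\log(1/\e)+1.$$
We sum this over $0\le j<(1-\lambda)M$. The variable $\xi$ is independent of $(T,U)$, and $(\xi,[U-\theta T]_N)$ determines $\dg G_M$ up to two possibilities. We obtain
$$H\big([T]_{\lfloor(1-\lambda)N\rfloor}\,\big|\,[U-\theta T]_N\big)\le\frac{\lambda sN}2+\frac{\lambda sN}8+O(n).$$
The exceptional $\theta$ have measure at most $\lambda s/8$, and for them the left side is at most $N$. Integrating in $\theta$ finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec.proofs}
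We first prove the entropy form of Theorem \ref{thm.curve}.

\begin{proposition}\label{prop.curve}
Let $K\ge2$ be an integer and $0<s\le1/2$. Let $X\in[1,2]$ be $s$-Frostman, and let $P$ be a bounded random point of $\R^2$ which is independent of $X$. Assume that the supports of $X$ and $P$ have upper box dimension less than $Ks$. Then
$$h(\gamma(X)+P)\ge s+h(P)-C_K\omega(s)s,$$
where $C_K$ depends only on $K$.
\end{proposition}
\begin{proof}
Let $\lambda=CK\omega(s)^2$, so that \eqref{eq.small} holds with $2K$ in place of $K$. We may assume that $\lambda\le1/4$. Otherwise the claim is trivial for large $C_K$, since $h(P)\le Ks$. Write $P=(T,U)$, $V=\gamma(X)+P$, and
$$u(y)=H([X]_y),\qquad g(y)=H([P]_y),\qquad v(y)=H([V]_y).$$
For large $y$ we have $u(y),g(y)\le Ksy$. The $O(1)$ terms below may depend on $f$ and on the laws of $X$ and $P$.

\step{1}{Reduction to a projection}
Let $a$ be a large integer. Put $\theta=f'(X)$ and $\theta_a=f'(2^{-a}[X]_a)$. The pair $([X]_a,[P]_a)$ determines $[V]_a$ up to $O(1)$ possibilities, so
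$$v(2a)-v(a)\ge H([V]_{2a}\,|\,[X]_a,[P]_a)-O(1).$$
By Taylor's theorem, $[X]_a$ determines $f(X)-\theta_aX$ to within $O(2^{-2a})$. Since
$$V\cdot(-\theta_a,1)=(U-\theta_aT)+(f(X)-\theta_aX),$$
the pair $([V]_{2a},[X]_a)$ determines $[U-\theta_aT]_{2a}$ up to $O(1)$ possibilities. Also, $([V]_{2a},P)$ determines $[X]_{2a}$ up to $O(1)$ possibilities. The chain rule and independence give
$$v(2a)-v(a)\ge H([U-\theta_aT]_{2a}\,|\,X,[P]_a)+u(2a)-u(a)-O(1).$$
Given $X$ and $[P]_a$, the number $(\theta-\theta_a)T$ is known to within $O(2^{-2a})$. So we may replace $\theta_a$ by $\theta$. The entropy on the right then equals $g(2a)-g(a)-D_a+O(1)$, where
$$D_a=H\big([T]_{2a}\,\big|\,[U-\theta T]_{2a},X,[P]_a\big).$$

\step{2}{Estimating $D_a$}
As $f'$ is bi-Lipschitz, the law $\nu$ of $\theta$ satisfies \eqref{eq.nu} for some $C_0$. Condition on $[P]_a$, which does not change the law of $\theta$, and rescale the corresponding square to $[0,1)^2$. The rescaled point meets at most $2^{2Ksa}$ dyadic squares of side $2^{-a}$. Let $a'=a+\lfloor(1-\lambda)a\rfloor$. Proposition \ref{prop.proj}, with $2K$ in place of $K$ and $N=a$, gives
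$$H\big([T]_{a'}\,\big|\,[U-\theta T]_{2a},X,[P]_a\big)\le\lambda sa+O(1).$$
The variables $X$, $[T]_{a'}$ and $[U-\theta T]_{2a}$ determine $[P]_{a'}$ up to $O(1)$ possibilities. Thus $D_a\le\lambda sa+g(2a)-g(a')+O(1)$. Altogether,
\begin{equation}\label{eq.block}
v(2a)-v(a)\ge(u+g)(2a)-(u+g)(a)-\lambda sa-\beta(a)-O(1),
\end{equation}
where $\beta(a)=g(2a)-g(a')$.

\step{3}{Summing over scales}
Let $m=\lceil\log(1/\lambda)\rceil$ and let $N$ be large. Choose $N'$ uniformly among the multiples of $2^m$ in $[(1-\sqrt\lambda)N,N]$. There are about $\sqrt\lambda N2^{-m}$ choices.

Fix $1\le i\le m$. Each increment $g(y+1)-g(y)$ occurs in $\beta(2^{-i}N')$ for at most $C\lambda N2^{-m}$ choices of $N'$, and only if $y<2^{1-i}N$. So the average of $\beta(2^{-i}N')$ is at most
$$C\sqrt\lambda\,g(\lceil2^{1-i}N\rceil)\le C\sqrt\lambda\,Ks2^{-i}N.$$
We can therefore fix $N'$ such that $\sum_{i=1}^m\beta(2^{-i}N')\le C\sqrt\lambda KsN$.

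Add \eqref{eq.block} over $a=2^{-i}N'$, $1\le i\le m$, and use $(u+g)(2^{-m}N')\le2\lambda KsN$. This gives
$$v(N)\ge v(N')\ge u(N')+g(N')-C\sqrt\lambda KsN-O(m).$$
Finally,
$$u(N')+g(N')\ge(s+h(P)-o(1))(1-\sqrt\lambda)N.$$
Since $h(P)\le Ks$ and $\sqrt\lambda\le C\sqrt K\omega(s)$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The set $kA$ contains a translate of $A$, and $A^{(k)}$ contains a nonzero dilate of $A$. If $\dimp A\ge ks$, then in each of the three sums one term is at least $ks$ and the other is at least $s$. So we assume that $\dimp A<ks$.

Let $s/2<s'<s$. By Lemma \ref{lem.dim}, there is an $s'$-Frostman $X\in A$ whose support has upper box dimension less than $ks$. Restricting $X$ and dilating $A$, we may assume that $X\in[1,2]$. Let $X_1,X_2,\dots,Y_1,Y_2,\dots$ be independent copies of $X$, and put
$$P_j=\big(X_1+\dots+X_j,\ \ln(Y_1\cdots Y_j)\big).$$
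For $j\le k$ the support of $P_j$ has upper box dimension less than $4k^2s'$. Take $f=\ln$, with $X$ independent of $P_j$. The two coordinates of $\gamma(X)+P_j$ have the same laws as those of $P_{j+1}$, and the coordinates of $P_{j+1}$ are independent. By subadditivity of entropy and Proposition \ref{prop.curve},
$$h(P_{j+1})\ge h(\gamma(X)+P_j)\ge s'+h(P_j)-C_k\omega(s')s'.$$
Since $h(P_1)\ge2s'$, after enlarging $C_k$ we get $h(P_k)\ge(k+1-C_k\omega(s'))s'$.

On the other hand,
$$H([P_k]_N)=H([X_1+\dots+X_k]_N)+H([Y_1\cdots Y_k]_N)+O(1).$$
The lower limit of a sum is at most the lower limit of either term plus the upper limit of the other. By Lemma \ref{lem.dim}, each of the three quantities in the theorem is therefore at least $h(P_k)$. It remains to let $s'\to s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.curve}]
The first claim is trivial if $\dimh P=0$, or if $\Gamma$ or $P$ has packing dimension at least $(k+1)s$. Otherwise, Lemma \ref{lem.dim} provides independent random points $\gamma(X)\in\Gamma$ and $Z\in P$, with Frostman exponents arbitrarily close to $s$ and $\dimh P$, whose supports have upper box dimension less than $(k+1)s$. Apply Proposition \ref{prop.curve} with $K=2(k+1)$, and then Lemma \ref{lem.dim}(2).

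For the second claim we may likewise assume that $\dimp\Gamma<ks$, and choose $X$ with support of upper box dimension less than $ks$. We then apply Proposition \ref{prop.curve}, with $K=2k^2$, to the random points $\gamma(X_1)+\dots+\gamma(X_j)$ for $j=1,\dots,k-1$.
\end{proof}

\begin{remark}\label{rem.sharp}
Here is the standard example showing that $k+1$ cannot be increased. Let $D$ be the set of integers in $\bigcup_{q\ge1}[q^2,q^2+s(2q+1))$, and let
$$A=\Big\{\sum_{i\in D}a_i2^{-i}:\ a_i\in\{0,1\}\Big\}.$$
Since $D$ has density $s$, we have $\dimh A=\ubox A=s$. A run of $r$ consecutive positions of $D$ contributes at most $k2^r$ possibilities to an element of $kA$, and $O(\sqrt N)$ runs meet $[1,N]$. Hence $N_{2^{-N}}(kA)\le2^{sN+O_k(\sqrt N)}$, and $\ubox(kA)=s$. Also $\ubox(A^{(k)})\le ks$, because $A^{(k)}$ is a Lipschitz image of $A\times\dots\times A$. Together with Theorem \ref{thm.main}, this gives
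$$\lim_{s\to0}\ \inf_{\dimh A=s}\ \frac{\lbox(kA)+\ubox(A^{(k)})}{s}=k+1,$$
where the infimum is over bounded Borel sets.
\end{remark}

\end{document}
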